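\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hypertexnames=false]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bn}{\bar\nabla}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{Regularity for area maximizing submanifolds\\ by extrinsic distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an area maximizing submanifold of any codimension in a pseudo-Riemannian manifold is smooth and spacelike away from its null geodesics, provided the ambient curvature is nonnegative on totally isotropic planes. This curvature condition is necessary and sufficient for regularity in the local Plateau problem with acausal boundary. The proof localizes a Jacobi inequality with the extrinsic distance function.
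\end{abstract}

\section{Introduction}

In this paper, we establish interior regularity for area maximizing submanifolds in arbitrary codimension. The ambient space is a smooth manifold $N$ whose metric $\la\cdot,\cdot\ra$ has $n\ge2$ positive and $m\ge1$ negative directions. In the model case $\re^{n,m}=(\re^n\times\re^m,dx^2-dy^2)$, the submanifolds are graphs of maps $u:\Omega\subset\re^n\to\re^m$ which maximize
\begin{equation}\label{area}
\int_\Omega\sqrt{\det(I-Du^TDu)}\,dx\qquad\text{subject to }Du^TDu\le I.
\end{equation}
With $R(\xi,\zeta)=[\bn_\xi,\bn_\zeta]-\bn_{[\xi,\zeta]}$ the curvature of $N$, our hypothesis is
\begin{equation}\label{iso}
K(\xi,\zeta):=\la R(\xi,\zeta)\zeta,\xi\ra\ge0\qquad\text{whenever }\la\xi,\xi\ra=\la\xi,\zeta\ra=\la\zeta,\zeta\ra=0.
\end{equation}
A point of a submanifold is \textit{regular} if the submanifold is smooth and spacelike near it, and \textit{singular} otherwise.

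\begin{thm}\label{thm:reg}
Let $N$ satisfy \eqref{iso}, and let $M^n\subset N$ be weakly spacelike and locally area maximizing. Then a point of $M$ is singular if and only if it lies on a null geodesic segment contained in $M$. From each singular point there issue $k+1$ such segments, $1\le k\le\min(n,m)$, whose initial velocities are mutually orthogonal and sum to zero.
\end{thm}

The terms are defined as follows. An \textit{almost flat chart} consists of coordinates $X=(x,y)\in\re^n\times\re^m$, $|X|<100$, in which a positive constant multiple of the metric is within $\sigma$ of $dx^2-dy^2$ in $C^{10}$. Here $\sigma=\sigma(n,m)>0$ is a small constant fixed by the proof. By dilation, every point is the center of such a chart. Let $\Omega\subset B_1\subset\re^n$ be open, and let $u\in C(\overline\Omega)$ be locally Lipschitz in $\Omega$, with graph $M\subset\{|X|<10\}$. We call $M$ \textit{weakly spacelike} if its induced metric satisfies $g\ge0$ a.e. It is a \textit{maximizer} if its area $\int_\Omega\sqrt{\det g}\,dx$ is largest among weakly spacelike graphs with the same boundary. In Theorem \ref{thm:reg}, each point of $M$ is assumed to be the center of an almost flat chart in which $M$ is a maximizer over $B_1$.

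The (squared) \textit{extrinsic distance} in the chart is
$$
z(P,X)=z_P(X)=\la\exp_P^{-1}X,\exp_P^{-1}X\ra.
$$
A set is \textit{achronal} if $z\ge0$ on all pairs of its points, and \textit{acausal} if $z>0$ on all distinct pairs. The singular set can be read off from the boundary.

\begin{thm}\label{thm:plateau}
Assume \eqref{iso} in an almost flat chart. Let $\Omega\subset B_1$ be open, and let $\Gamma\subset\{|y|\le1\}$ be an achronal graph over $\pd\Omega$ which bounds some weakly spacelike graph. Then $\Gamma$ bounds a unique maximizer $M$. A point $p\in M\setminus\Gamma$ is singular if and only if
\begin{equation}\label{hull}
0\in\conv\{\exp_p^{-1}q:\ q\in\Gamma,\ z(p,q)=0\}.
\end{equation}
If $\Gamma$ is acausal, then every point of $M\setminus\Gamma$ is regular.
\end{thm}

The last assertion characterizes condition \eqref{iso}.

\begin{thm}\label{thm:nec}
Suppose \eqref{iso} fails at $p\in N$. Then in arbitrarily small almost flat charts centered at $p$, there is an acausal graph $\Gamma$ over a sphere which bounds a weakly spacelike graph, but every weakly spacelike graph with boundary $\Gamma$ contains $p$ and is singular there.
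\end{thm}

In flat space, scaling removes all restrictions on size.

\begin{cor}\label{cor:flat}
Let $\Omega\subset\re^n$ be bounded and open, and let $\varphi:\pd\Omega\to\re^m$ be $1$-Lipschitz. Then \eqref{area} has a unique maximizer with boundary values $\varphi$. It is singular at $x\in\Omega$ if and only if $x$ lies in the convex hull of a subset of $\pd\Omega$ on which $\varphi$ preserves distances.
\end{cor}

Condition \eqref{iso} is automatic for $m=1$. It holds with equality for conformally flat metrics, including the pseudo-hyperbolic spaces. For a product $(\Sigma_1\times\Sigma_2,g_1-g_2)$ of Riemannian manifolds, it says that every sectional curvature of $g_1$ is at least every sectional curvature of $g_2$.

\smallskip
For $m=1$, regularity away from light rays is due to Bartnik-Simon \cite{BS} in Minkowski space and to Bartnik \cite{B} in Lorentzian manifolds. These works also allow a prescribed mean curvature, which we do not consider; see De Filippis-Mingione \cite{DM} for recent results with unbounded mean curvature. For $m\ge2$, the integrand in \eqref{area} is not concave and the equation is a system. Light segments can also end in the interior, as on the edges of a triangle in Corollary \ref{cor:flat}.

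\smallskip
The earlier work in higher codimension concerns smooth solutions. The Dirichlet problem in $\re^{n,m}$ was solved by Thorpe \cite{T} for small data and by Y. Li \cite{Li} for smooth acausal data; the latter is the result closest to ours. Plateau problems in pseudo-hyperbolic spaces were solved by Labourie-Toulisse-Wolf \cite{LTW} and Seppi-Smith-Toulisse \cite{SST}. To our knowledge, the regularity of general weakly spacelike maximizers was open for $m\ge2$, even in flat space.

\smallskip
Curvature on isotropic planes is familiar from optimal transport. Kim-McCann \cite{KM} expressed the Ma-Trudinger-Wang condition \cite{MTW} as a sign on certain such planes in signature $(n,n)$, and Kim-McCann-Warren \cite{KMW} showed that optimal maps have area maximizing graphs. Brendle-L\'eger-McCann-Rankin \cite{BLMR} used this picture to derive a priori estimates under a strict sign. Theorem \ref{thm:nec} is a counterpart of Loeper's necessity theorem \cite{Lo}. Since our submanifolds need not be Lagrangian, \eqref{iso} involves all isotropic planes, and our results do not contain that theory.

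\smallskip
Our approach comes from Shankar and Yuan's proof \cite{SY} of regularity for the Monge-Amp\`ere equation. On the maximal Lagrangian graph of the gradient, they localize Yuan's Jacobi inequality \cite{Y} by a Korevaar type cut-off built from the extrinsic distance. The use of this distance on maximal hypersurfaces goes back to Cheng-Yau \cite{CY}. We show that both ingredients, the Jacobi inequality and the upper bound for $\Delta_gz$, survive on arbitrary maximal submanifolds under \eqref{iso}. In \cite{SY}, the outcome is a doubling inequality between two extrinsic balls. Adding a convex term in the manner of Pogorelov \cite{P}, we dispense with the inner ball. The center may then be moved off the submanifold, and this freedom detects the exact singular set \eqref{hull}. The same distance supplies boundary barriers and a comparison principle, which show that every maximizer is locally a limit of smooth solutions.

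\smallskip
It remains to be seen how much partial regularity maximizers retain when \eqref{iso} fails.

\section{Extrinsic estimates}

We work in an almost flat chart, with points in $\{|X|<10\}$. The Euclidean norm is $|\cdot|$, except that $|\nabla_gf|$ and $|\cdot|_g$ are measured in $g$. Unless stated otherwise, $c,C>0$ depend only on $n,m$, and $\sigma$ is small in terms of these constants. Put $P=(x_P,y_P)$, $d=|X-P|$, and $V=\frac12\bn z_P=-\exp_X^{-1}P$. The geodesic equation and the Gauss lemma give
\begin{gather}
z(P,X)=|x-x_P|^2-|y-y_P|^2+\mathcal E_{P,X}(X-P,X-P),\qquad\|\mathcal E\|_{C^4}\le C\sigma,\label{zexp}\\
V=X-P+O(\sigma d^2),\qquad\la V,V\ra=z,\qquad\bn_VV=V,\label{V}
\end{gather}
where $\mathcal E$ is a bilinear form depending on $(P,X)$. In particular, $z$ is strictly concave in $y$, and $z\ge0$ implies $|y-y_P|\le2|x-x_P|$. Vectors with $dx=0$ are called \textit{vertical}; the metric is negative definite on them.

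\subsection{Gradient estimate on extrinsic balls}

Assume \eqref{iso}. The \textit{tilt} of a spacelike $n$-plane $\Pi$ with orthonormal basis $e_i$ is $T(\Pi)=\sum|e_i|^2$. By the singular value decomposition, there are orthonormal bases $F_\alpha$ of the vertical space, $E_i$ of its orthogonal complement, $e_i$ of $\Pi$, and $\nu_\alpha$ of $\Pi^\perp$, such that for $i\le\min(n,m)$,
\begin{equation}\label{frame}
e_i=c_i(E_i+\lambda_iF_i),\quad\nu_i=c_i(\lambda_iE_i+F_i),\quad0\le\lambda_i<1,\quad c_i=(1-\lambda_i^2)^{-1/2}.
\end{equation}
For larger indices, $e_i=E_i$, $\nu_\alpha=F_\alpha$, and we set $\lambda=0$, $c=1$. Thus $T$ is comparable to $\sum c_i^2$. Expanding a vector $\xi$ in this frame, with $\xi^\top$ its projection to $\Pi$, gives
\begin{equation}\label{norm}
|\xi|^2\le CT\left(2|\xi^\top|_g^2-\la\xi,\xi\ra\right).
\end{equation}

A \textit{maximal graph} is a smooth spacelike graph with zero mean curvature over a subset of $B_1$. On it, $\Delta_gf=\sum\bn^2f(e_i,e_i)$ for every ambient function $f$. Since $2|dx(e_i)|^2\ge(1-C\sigma)|e_i|^2$, we have
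\begin{equation}\label{convex}
\Delta_g|x-x_0|^2\ge T/2\qquad\text{for }|x_0|\le2.
\end{equation}
The function $w=(\det g)^{-1/2}$ is comparable to $\prod c_i$, so $a=(we^{|x|^2/8})^{1/(2n)}$ satisfies
\begin{equation}\label{aT}
a\le CT,\qquad T\le Ca^{4n}.
\end{equation}
The following extends the Jacobi inequality of \cite{Y}. For product metrics, the underlying formula for $\Delta_g\ln w$ is in Li-Salavessa \cite{LS}.

\begin{prop}[Jacobi inequality]\label{prop:jac}
On a maximal graph,
\begin{equation}\label{jac}
\Delta_ga\ge2\frac{|\nabla_ga|^2}{a}+cTa.
\end{equation}
\end{prop}

\begin{proof}
Write $w=\omega(\be)$, where $\omega=dx_1\wedge\dots\wedge dx_n$ and $\be=e_1\wedge\dots\wedge e_n$. We compute at one point in the frame \eqref{frame}. Let $\sum h^\alpha_{ik}\nu_\alpha$ be the second fundamental form, with $h^\alpha=0$ for $\alpha>m$. Let $\be_{i\alpha}$ denote $\be$ with $e_i$ replaced by $\nu_\alpha$, and similarly $\be_{i\alpha,j\beta}$. The Codazzi equation and $\sum_ih^\alpha_{ii}=0$ give
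\begin{gather*}
\bn_{e_k}\be=\sum h^\alpha_{ik}\be_{i\alpha},\\
\Delta_g\be=\sum(h^\alpha_{ik})^2\,\be+\sum_{i\ne j}h^\alpha_{ik}h^\beta_{jk}\,\be_{i\alpha,j\beta}+\sum\la R(e_i,e_k)e_k,\nu_\alpha\ra\,\be_{i\alpha}.
\end{gather*}
Because $\nu_\alpha=\lambda_\alpha e_\alpha+F_\alpha/c_\alpha$ and $\omega$ annihilates vertical vectors,
\begin{gather*}
\omega(\be_{i\alpha})=w\lambda_i\delta_{i\alpha},\qquad\omega(\be_{i\alpha,j\beta})=w\lambda_i\lambda_j(\delta_{i\alpha}\delta_{j\beta}-\delta_{i\beta}\delta_{j\alpha}),\\
|\be|\le Cw,\qquad|\be_{i\alpha}-\lambda_i\delta_{i\alpha}\be|\le Cw/c_\alpha.
\end{gather*}
Hence $e_k(\ln w)=t_k+\theta_k$, where $t_k=\sum_i\lambda_ih^i_{ik}$ and $\theta_k=(\bn_{e_k}\omega)(\be)/w=O(\sigma\sqrt T)$. Next we expand
$$
\Delta_gw=\sum(\bn^2_{e_k,e_k}\omega)(\be)+2\sum(\bn_{e_k}\omega)(\bn_{e_k}\be)+\omega(\Delta_g\be).
$$
The terms $|t|^2+2t\cdot\theta$ cancel in $\Delta_g\ln w=\Delta_gw/w-|t+\theta|^2$, leaving
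\begin{equation}\label{lnw}
\Delta_g\ln w\ge Q+\sum\lambda_i\la R(e_i,e_k)e_k,\nu_i\ra-C\sigma T-C\sigma\sqrt T\sum|h^\alpha_{ik}|/c_\alpha,
\end{equation}
where
$$
Q=\sum(h^\alpha_{ik})^2-\sum\lambda_i\lambda_jh^j_{ik}h^i_{jk}=\sum\frac{(h^\alpha_{ik})^2}{c_\alpha^2}+\frac12\sum_{i,j,k}(\lambda_ih^i_{jk}-\lambda_jh^j_{ik})^2.
$$
The first sum on the right absorbs the last term of \eqref{lnw}, up to $C\sigma T$. Zero mean curvature gives $t_j=\sum_{i\ne j}(\lambda_ih^i_{ji}-\lambda_jh^j_{ii})$. Keeping only $k\in\{i,j\}$, we see that the second part of $Q$ is at least $|t|^2/(n-1)\ge|t+\theta|^2/n-|\theta|^2$.

For $i\le\min(n,m)$, the vectors $\ell_i=E_i+F_i$ are null and mutually orthogonal, and both $e_i$ and $\nu_i$ equal $c_i\ell_i+O(1/c_i)$. So for $i,k\le\min(n,m)$, condition \eqref{iso} yields
$$
\la R(e_i,e_k)e_k,\nu_i\ra\ge c_i^2c_k^2K(\ell_i,\ell_k)-C\sigma(c_i^2+c_k^2)\ge-C\sigma T.
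$$
The other curvature terms have $\lambda_i=0$ or $c_k=1$, and are $O(\sigma T)$. Therefore
$$
\Delta_g\ln w\ge\tfrac1n|\nabla_g\ln w|^2-C\sigma T.
$$
For $b=\ln w+|x|^2/8$, we use \eqref{convex} and $|\nabla_g|x|^2|^2\le4T$ to get
$$
\Delta_gb\ge\frac{|\nabla_gb|^2}{2n}+\Big(\frac1{16}-\frac1{16n}-C\sigma\Big)T.
$$
This is \eqref{jac} for $a=e^{b/(2n)}$.
\end{proof}

In flat space, $\Delta_gz=2n$. Curvature produces an error of size $T$, too large for a cut-off function. Condition \eqref{iso} gives the main part of this error a sign, much as in the maximum principle of \cite{Lo,KM}.

\begin{lemma}\label{lem:hess}
Let $S=\frac12\bn^2z_P-\la\cdot,\cdot\ra$. For every vector $\xi$ at $X$,
\begin{equation}\label{hess}
S(\xi,\xi)\le C\sigma\left(d^2|\la\xi,\xi\ra|+|z||\xi|^2+d\,|\la V,\xi\ra||\xi|\right).
\end{equation}
If $\la\xi,\xi\ra\ge0$ and $\xi\perp V$, then the differential $J$ of $\exp_P^{-1}$ at $X$ satisfies
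\begin{equation}\label{rauch}
\la J\xi,J\xi\ra\ge(1-C\sigma d^2)\la\xi,\xi\ra-C\sigma|z||\xi|^2.
\end{equation}
\end{lemma}

\begin{proof}
The tensor $S$ vanishes to second order at $P$, so $|S|\le C\sigma d^2$ and $|DS|\le C\sigma d$. We also regard $S$ as a self-adjoint operator. Let $\gamma:[0,1]\to N$ be the geodesic from $P$ to $X\ne P$. The identity $\bn_VV=V$ and its derivative give, in a parallel frame along $\gamma$,
\begin{equation}\label{ric}
S\gamma'=0,\qquad(tS)'=-S^2-t^2R(\cdot,\gamma')\gamma'.
\end{equation}

Suppose first that $z=0$. Then $S$ descends to $W=\gamma'^\perp/\re\gamma'$, which has signature $(n-1,m-1)$. We claim that
\begin{equation}\label{screen}
S(\xi,\xi)\le C\sigma d^2|\la\xi,\xi\ra|\qquad\text{for }\xi\perp V.
\end{equation}
This is clear for $m=1$, when $W$ is definite. For $m\ge2$, take a parallel orthonormal basis of $W$ represented by bounded vectors, with associated Euclidean norm $\|\ell\|^2=\la A\ell,\ell\ra$. Put
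$$
f(t)=\max\{tS(\ell,\ell):\ \ell\in W,\ \la\ell,\ell\ra=0,\ \|\ell\|=1\}.
$$
At a maximizer, Lagrange multipliers give $tS\ell=\alpha\ell+fA\ell$ with $|\alpha|+|f|\le Ct|S|$. As $\ell$ is null, $|\la S\ell,S\ell\ra|\le C|S||f|/t\le C|f|$. Since $K(\ell,\gamma')\ge0$, equation \eqref{ric} shows that the Lipschitz function $f$ obeys $f'\le C|f|$ a.e. From $f(0)=0$ we get $f\le0$, so $S\le0$ on the null cone of $W$. Every nonzero $\xi\in W$ lies within $|\la\xi,\xi\ra|/\|\xi\|$ of that cone, and \eqref{screen} follows. A general vector $\xi$ lies within $C|\la V,\xi\ra|/d$ of $V^\perp$, which proves \eqref{hess} for $z=0$.

If $|z|\ge cd^2$, then \eqref{hess} follows from $|S|\le C\sigma d^2$. If $|z|<cd^2$ with $c$ small, then by \eqref{zexp} there is $X'$ with $z_P(X')=0$ and $|X'-X|\le C|z|/d$. Transferring \eqref{hess} from $X'$ to $X$ costs at most $C\sigma|z||\xi|^2$.

For \eqref{rauch}, let $Y$ be the Jacobi field with $Y(0)=0$ and $Y(1)=\xi$. Then $Y'(0)=J\xi$, $Y\perp\gamma'$, $|Y|\le Ct|\xi|$, and $tY'=Y+SY$. By \eqref{hess}, the function $\phi=\la Y,Y\ra/t^2$ satisfies
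$$
\phi'=2S(Y,Y)/t^3\le C\sigma\left(d^2|\phi|+|z(P,X)||\xi|^2\right).
$$
Gronwall's inequality for $(\phi(1)-\phi(t))_+$, run backwards from $t=1$, gives \eqref{rauch}.
\end{proof}

Tracing \eqref{hess} on a maximal graph, we obtain for any center $P$
\begin{equation}\label{lapz}
\Delta_gz_P\le2n+C\sigma\left(d^2+|z_P|T+d\sqrt T\,|\nabla_gz_P|\right).
\end{equation}

\begin{prop}[Gradient estimate]\label{prop:grad}
Let $M$ be a compact maximal graph, and let $P$ be any point, not necessarily on $M$. If $0<r\le1$ and $z_P\ge4r^2$ on $\pd M$, then
\begin{equation}\label{grad}
T\le Cr^{-16n}\qquad\text{on }M\cap\{z_P<r^2\}.
\end{equation}
\end{prop}

\begin{proof}
The cut-off $\eta=2r^2(1+|x|^2)-z_P$ is nonpositive on $\pd M$. Where $\eta>0$, we have $|z_P|\le\eta+4r^2$ and $|\nabla_gz_P|\le|\nabla_g\eta|+4r^2\sqrt T$. In \eqref{lapz}, the resulting terms $C\sigma r^2T$ are absorbed by \eqref{convex}. Thus
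$$
\Delta_g\eta\ge-C-C\sigma\big(\eta T+\sqrt T|\nabla_g\eta|\big),\qquad\text{so}\qquad\Delta_g\eta^2\ge-C\eta-C\sigma\eta^2T.
$$
At a positive maximum of $\eta_+^2a$, we have $\nabla_g\eta^2=-\eta^2\nabla_ga/a$, and \eqref{jac} gives
$$
0\ge a\Delta_g\eta^2+\eta^2\Big(\Delta_ga-2\frac{|\nabla_ga|^2}{a}\Big)\ge a\left(-C\eta+(c-C\sigma)\eta^2T\right).
$$
Hence $\eta T\le C$ there. By \eqref{aT} and $\eta\le C$, we conclude that $\eta_+^2a\le C$ on $M$. Since $\eta\ge r^2$ on $\{z_P<r^2\}$, another use of \eqref{aT} gives \eqref{grad}.
\end{proof}

\subsection{Sign of the extrinsic distance}

This subsection does not use \eqref{iso}. The quantity $\la\xi,\xi\ra$ is concave in the $y$-component of $\xi$. Consequently, the a.e. condition $g\ge0$ passes to limits of difference quotients, and every Lipschitz curve in the interior of a weakly spacelike graph has $\la\dot X,\dot X\ra\ge0$ a.e.

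\begin{lemma}\label{lem:achr}
Let $M$ be a weakly spacelike graph over $\overline\Omega$ with boundary $\Gamma$.

\emph{(a)} If $\Gamma$ is achronal, then so is $M$. If in addition $p\in M\setminus\Gamma$, $P\in M$, and $z(P,p)=0$, then the geodesic from $p$ to $P$ stays in $M$ until it reaches $P$ or $\Gamma$.

\emph{(b)} Suppose $\Gamma$ is achronal, $x_P\notin\overline\Omega$, and $|X-P|^2\le100|x-x_P|$ on $M$. If $z_P\ge0$ on $\Gamma$, then $z_P\ge0$ on $M$.

\emph{(c)} If $\Omega=B_1$, then the part of $M$ over $\overline B_{1/4}$ is achronal, and two of its points with $z=0$ are joined by a geodesic in $M$.
\end{lemma}

\begin{proof}
In each case $u$ is $2$-Lipschitz on $\overline\Omega$. Let $P$ lie on $M$ or be as in (b). By \eqref{V}, the $x$-component of $V$ satisfies
\begin{equation}\label{Vx}
|V^x-(x-x_P)|\le|x-x_P|/4\qquad\text{on }M.
\end{equation}
Starting from $p\in M\setminus\Gamma$, solve $\dot x=-V^x(x,u(x))$ until $X=(x,u(x))$ meets $\Gamma$. Then $|x(t)-x_P|\le e^{-3t/4}|x(0)-x_P|$. The vector $U=\dot X+V$ is vertical, so
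$$
\dot z_P+z_P=2\la V,\dot X\ra+\la V,V\ra=\la U,U\ra-\la\dot X,\dot X\ra\le\la U,U\ra\le0.
$$
Thus $e^tz_P$ is nonincreasing. If the curve never meets $\Gamma$, then $P\in M$ and $e^tz_P=O(e^{-t/2})\to0$. It follows that $z_P(p)\ge0$, provided the curve avoids $\Gamma$ or $z_P\ge0$ on $\Gamma$. In that case, equality forces $U=0$, so the curve runs along the geodesic toward $P$.

This proves (b). It also proves (c), where the curve cannot reach $\pd B_1$. For (a), apply it first with $P\in\Gamma$ and then with $P\in M$.
\end{proof}

Vertical contraction makes achronal sets acausal. If $z((x,y),(x',y'))=z_1\ge0$ and $0\le t\le1$, then
\begin{equation}\label{contract}
z((x,ty),(x',ty'))\ge\min\left\{\tfrac12|x-x'|^2,\ z_1+\tfrac18(1-t)|x-x'|^2\right\}.
\end{equation}
Indeed, if $|y-y'|\le|x-x'|/2$, then \eqref{zexp} gives the first bound. Otherwise the flat part of \eqref{zexp} gains at least $(1-t)|x-x'|^2/4$, while the error changes by at most $C\sigma(1-t)|x-x'|^2$.

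\section{Smooth approximation}

Throughout this section we assume \eqref{iso}.

\subsection{Dirichlet problem}

A spacelike graph $X=(x,u(x))$ is maximal when $g^{ij}\bn_{X_i}X_j$ is tangent to it. This is a system
\begin{equation}\label{sys}
g^{ij}(x,u,Du)u_{ij}=f(x,u,Du),
\end{equation}
where $f=0$ if the ambient metric has constant coefficients. It is uniformly elliptic when $T$ is bounded.

\begin{lemma}\label{lem:high}
For solutions of \eqref{sys} on an open set $U$, a bound on $T$ implies bounds on all derivatives on compact subsets. If $U$ is smooth and $u\in C^\infty(\overline U)$, then bounds on $T$ and $\|u\|_{C^3(\pd U)}$ imply a bound on $\|u\|_{C^2(\overline U)}$, uniformly over almost flat metrics.
\end{lemma}

\begin{proof}
By Schauder theory it suffices to bound $D^2u$. If this fails along a sequence, we rescale the graphs about a maximum point of $\operatorname{dist}(x,\pd U)|D^2u|$ in the interior case (after shrinking $U$), or of $|D^2u|$ in the global case, so that $|D^2u|=1$ there. The rescaled coefficients are locally uniformly Lipschitz. Schauder estimates then give a $C^2_{loc}$ limit which is not affine, has bounded tilt, and is maximal for a constant metric. It is defined on $\re^n$, or on a half-space with affine boundary values.

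The first case contradicts Ishihara's theorem \cite{I} that complete spacelike $n$-submanifolds of $\re^{n,m}$ with zero mean curvature are planes. In the second, take the half-space to be $\{x_n>0\}$ and subtract the affine boundary values. Each component $v$ solves $g^{ij}v_{ij}=0$ with $v/x_n$ bounded. Krylov's boundary estimate \cite[Theorem 9.31]{GT} gives $\operatorname{osc}_{B_r^+}(v/x_n)\le C(r/R)^\alpha$ for all $R>r$, with $C,\alpha>0$ independent of $r,R$. So $v$ is linear, again a contradiction.
\end{proof}

In flat space, the next result is due to Li \cite{Li}. Our barriers are perturbed light cones, modeled on those of \cite{BS,Li}.

\begin{prop}[Smooth solutions]\label{prop:dir}
Let $U\subset B_1$ be a smooth open set, and let $\Gamma$ be the graph of $\varphi\in C^\infty(\pd U)$ with $|\varphi|\le4$. If $z(q,q')\ge c_0|q-q'|^2$ on $\Gamma\times\Gamma$ for some $c_0>0$, then $\Gamma$ bounds a maximal graph which is smooth and spacelike up to the boundary.
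\end{prop}

\begin{proof}
We first bound $T$ for any such graph $M$. Since $a$ is subharmonic, it is enough to do so on $\Gamma$. There we must keep the inward conormal $\nu$ of $M$, normalized by $|\nu|=1$, away from the null cone.

Fix $q\in\Gamma$ and a null vector $\ell\perp T_q\Gamma$ with $|\ell|=1$. Its $x$-component is transverse to $\pd U$. Otherwise $\ell-\xi$ would be vertical for some $\xi\in T_q\Gamma$, while $\la\ell-\xi,\ell-\xi\ra=\la\xi,\xi\ra\ge0$, forcing $\ell=\xi=0$. We may therefore suppose that $\ell$ points inward. Below, $t$ and then $\delta$ are chosen small depending on $U,\varphi,c_0$, uniformly in $q,\ell$, and $M$.

Let $P_0=\exp_q(-t\ell)$. Then $x_{P_0}$ lies outside $\overline U$, at a distance comparable to $t$. On $\Gamma$, the function $z_{P_0}-z_q$ is $O(t)$ in $C^2$ and vanishes at $q$ with its gradient. Hence $z_{P_0}\ge\frac12c_0|\cdot-q|^2$ on $\Gamma$. Put $r=|x-x_{P_0}|$ and $\beta=r^\mu$, with $\mu=\mu(n,m)>2$ to be fixed. Choose a bounded $Y\perp T_q\Gamma$ with $\la Y,\ell\ra=1$, and set
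$$
P=\exp_q\left(-t\ell-\delta\kappa Y-\tfrac\delta2\bn\beta\right).
$$
We determine $\kappa$ by $z_P(q)=\delta\beta(q)$, which reads $2t\kappa=\beta(q)-t\,d\beta(\ell)+O(\delta)$. Since $t\,d\beta(\ell)=\mu\beta(q)(1+O(t))$, there is a solution $\kappa$ which is bounded and uniformly negative as $\delta\to0$. At $q$,
\begin{equation}\label{bgrad}
\bn(z_P-\delta\beta)=2(t\ell+\delta\kappa Y)\perp T_q\Gamma.
\end{equation}
As $z_P-\delta\beta$ is $O(\delta)$-close to $z_{P_0}$ in $C^2$, we get $z_P\ge\delta\beta$ on $\Gamma$. Also $|X-P|^2\le10|x-x_P|^2+Ct^2$ on $M$, so Lemma \ref{lem:achr}(b) applies and $z_P\ge0$ on $M$.

We claim that $z_P\ge\delta\beta$ on $M$. If not, $z_P/\beta$ has an interior minimum $\delta'\in[0,\delta)$. At that point $d\le Cr$, and $Z=V-\frac12\delta'\bn\beta$ is normal to $M$. By \eqref{Vx}, for small $\delta$,
$$
dr(Z)\ge r/2,\qquad-\la Z,Z\ra\le2\mu\delta'r^\mu.
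$$
Let $\xi$ be the tangent vector for which $Z-\xi$ is vertical. Then $\la\xi,\xi\ra\le-\la Z,Z\ra$ and $dr(\xi)=dr(Z)$, so $r^2/4\le2\mu\delta'r^\mu|\nabla_gr|^2$. Together with \eqref{convex}, this gives
$$
\delta'\Delta_g\beta=\delta'\mu r^{\mu-2}\left(\tfrac12\Delta_gr^2+(\mu-2)|\nabla_gr|^2\right)\ge\tfrac14\delta'\mu r^{\mu-2}T+\tfrac18(\mu-2).
$$
On the other hand, \eqref{lapz} and $\nabla_gz_P=\delta'\nabla_g\beta$ give $\Delta_gz_P\le C+C\sigma\delta'\mu r^\mu T$. For $\mu$ large, $\Delta_g(z_P-\delta'\beta)<0$ at a minimum. This proves the claim.

Differentiating at $q$ and using \eqref{bgrad}, we find $\la t\ell+\delta\kappa Y,\nu\ra\ge0$, whereas $\la t\ell+\delta\kappa Y,\ell\ra=\delta\kappa<0$. Thus $\nu$ stays a fixed distance from every $\ell$, and $T$ is bounded. Lemma \ref{lem:high} now bounds $u$ in $C^2(\overline U)$. Also $|u|\le6$, since $u$ is $2$-Lipschitz.

For existence, deform the data to zero through $s\varphi$, $0\le s\le1$. Then deform the metric to a constant one by evaluating its coefficients at $sX$. The hypotheses hold uniformly along this path, by \eqref{contract} and the scale invariance of \eqref{iso}, and so do the bounds above. Consider the open set of $v\in C^{1,1/2}(\overline U)$ with spacelike graph, $|v|<7$, and with tilt and norm below a large constant. Map $v$ to the solution of the linear Dirichlet problem $g^{ij}(x,v,Dv)u_{ij}=f(x,v,Dv)$. This compact map has no fixed point on the boundary of the set at any stage of the deformation. At the last stage it is the zero map, which has Leray-Schauder degree one. Hence the original problem has a solution, and it is smooth by Schauder theory.
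\end{proof}

\subsection{Comparison under extrinsic distance}

Because of the constraint $g\ge0$, a maximizer is not known at the outset to solve \eqref{sys}. It does satisfy a viscosity property, like the one Savin \cite{S} uses for the minimal surface system.

\begin{lemma}\label{lem:visc}
Let $q$ be an interior point of a maximizer $M$, and let $\psi$ be smooth near $q$. Suppose there is $\delta>0$ such that $\tr_\Pi\bn^2\psi\ge\delta T(\Pi)$ for every spacelike $n$-plane $\Pi$ at $q$. Then $\psi|_M$ has no local maximum at $q$.
\end{lemma}

\begin{proof}
Suppose it does. After subtracting $\psi(q)+|X-q|^4$, the maximum is strict and equal to zero. Identifying nearby tangent spaces by a smooth orthonormal frame, we see that the hypothesis holds near $q$ with $\delta/2$. Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,-\ep]$ and $\chi'>0$ elsewhere. For small $\ep$, the flow $\Phi_t$ of $\bn(\chi\circ\psi)$, applied to $M$ near $q$, moves only a small compact piece. For small $t>0$, the result is a Lipschitz graph with the same boundary.

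Take a spacelike plane with its graph basis, and let $G_t$ be the Gram matrix of the image of this basis under $d\Phi_t$. While $G_t>0$, the image plane $\Pi_t$ has $T(\Pi_t)\ge c(\det G_t)^{-1/n}$, and
$$
\frac d{dt}\ln\det G_t=2\tr_{\Pi_t}\bn^2(\chi\circ\psi)\ge\delta\chi'\,T(\Pi_t).
$$
Hence $G_t$ stays positive, and
$$
(\det G_t)^{1/n}\ge(\det G_0)^{1/n}+c\delta\int_0^t\chi'(\psi\circ\Phi_s)\,ds.
$$
By continuity, $G_t\ge0$ and the same inequality hold for weakly spacelike planes. The deformed graph is therefore admissible and has strictly larger area, a contradiction.
\end{proof}

Maximizing the timelike separation is a known way to compare two smooth solutions \cite{Li,LTW}. Here only one graph is smooth, and a weight absorbs the curvature errors.

\begin{prop}[Comparison]\label{prop:comp}
Let $M$ be a maximizer and $M'$ a compact maximal graph. Put $\rho=2-|x|^2$ and
$$
s=\max_{q\in M,\ p\in M'}\frac{-z(q,p)}{\rho(p)}.
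$$
If $s>0$, then every maximizing pair has $q\in\pd M$ or $p\in\pd M'$.
\end{prop}

\begin{proof}
Suppose both points are interior. The function $H(q',p')=z(q',p')+s\rho(p')$ is nonnegative on $M\times M'$ and vanishes at $(q,p)$. Let $g$, $T$, and $\top$ refer to $T_pM'$, and put $\tau=sT$ and $d=|q-p|$. Note that $|z(q,p)|\le2s$.

We first vary $p$. There $\nabla_gz_q=-s\nabla_g\rho$, so $Y=\exp_p^{-1}q$ has $|Y^\top|_g\le s\sqrt T$. By \eqref{norm}, $d^2\le C(\tau^2+\tau)$, and since $d$ is bounded, $d^2\le C\tau$. The Hessian $B_0=\frac12\nabla_g^2H(q,\cdot)$ at $p$ is nonnegative. By \eqref{lapz} and \eqref{convex},
$$
0\le\tr B_0\le n+C\sigma\tau-\tau/4\le n-\tau/8.
$$
In particular $\tau\le8n$. The form $B=B_0+\frac{\tau}{16n}g$ is positive definite, with $\tr B\le n-\tau/16$.

We next build a test function at $q$. Let $V=\frac12\bn z_p(q)$, which is timelike, and let $J$ be the differential of $\exp_p^{-1}$ at $q$. The mixed second derivative of $z$ at $(q,p)$ is $-2\la J\cdot,\cdot\ra$. Choose a smooth map $\pi$ from an ambient neighborhood of $q$ to $M'$ with $\pi(q)=p$ and $d\pi(\xi)=B^{-1}(J\xi)^\top$. Then $\psi(X)=-H(X,\pi(X))$ has a local maximum zero on $M$ at $q$. At this point $\bn\psi=-2V$, and $B_0\le B$ gives
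\begin{equation}\label{psi}
\tfrac12\bn^2\psi(\xi,\xi)\ge\la B^{-1}(J\xi)^\top,(J\xi)^\top\ra-\tfrac12\bn^2z_p(\xi,\xi).
\end{equation}

Let $\la\xi,\xi\ra\ge0$. Write $\xi=\xi^0+tV$ with $\xi^0\perp V$, so that $\la\xi^0,\xi^0\ra=\la\xi,\xi\ra+t^2|z|$. Define
$$
L\xi=(J\xi^0)^\top,\qquad\mathcal Q(\xi)=\la B^{-1}L\xi,L\xi\ra\ge|L\xi|_g^2/n.
$$
Applying \eqref{norm} to $J\xi^0$ and using \eqref{rauch}, we get $|\xi^0|^2\le CT|L\xi|_g^2+C\sigma\tau|\xi^0|^2$. We absorb the last term and use \eqref{rauch} again:
\begin{equation}\label{L}
|\xi^0|^2\le CT|L\xi|_g^2,\qquad\la\xi,\xi\ra\le\la\xi^0,\xi^0\ra\le(1+C\sigma\tau)|L\xi|_g^2.
\end{equation}
Now \eqref{psi}, \eqref{hess}, and \eqref{L} give
$$
\tfrac12\bn^2\psi(\xi^0,\xi^0)\ge(1-C\sigma\tau)\mathcal Q(\xi)-\la\xi^0,\xi^0\ra.
$$
By \eqref{L}, $\sigma\tau\mathcal Q(\xi)$ dominates a positive multiple of $|\xi^0|^2$, while $d\psi(\xi)^2=4z^2t^2$. Enlarging $C$ and applying Cauchy-Schwarz to the terms containing $t$, we find a large $\Lambda$ and a small $\delta>0$, independent of $\xi$, such that
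\begin{equation}\label{psi2}
\tfrac12\bn^2(\psi+\Lambda\psi^2)(\xi,\xi)\ge(1-C\sigma\tau)\mathcal Q(\xi)-\la\xi,\xi\ra+\delta|\xi|^2.
\end{equation}

Finally, let $\xi_i$ be an orthonormal basis of a spacelike $n$-plane $\Pi$ at $q$. By \eqref{L}, the squared singular values of $L:\Pi\to T_pM'$ are at least $(1+C\sigma\tau)^{-1}$. For small $\sigma$,
$$
(1-C\sigma\tau)\sum\mathcal Q(\xi_i)\ge\frac{1-C\sigma\tau}{1+C\sigma\tau}\tr B^{-1}\ge\frac{1-C\sigma\tau}{1+C\sigma\tau}\cdot\frac{n^2}{n-\tau/16}\ge n.
$$
Summing \eqref{psi2} shows that $\psi+\Lambda\psi^2$ satisfies the hypothesis of Lemma \ref{lem:visc}. But it has a local maximum on $M$ at $q$, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{thm:reg} and \ref{thm:plateau}}

\textit{Step 1: Existence.} Let $\Gamma$ be as in Theorem \ref{thm:plateau}. By Lemma \ref{lem:achr}(a), the admissible graphs are exactly the achronal ones with boundary $\Gamma$. They are $2$-Lipschitz, satisfy $|u|\le3$, and form a compact set under uniform convergence.

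To see that area is upper semicontinuous, we use Mealy's reversed calibration inequality \cite{Me}. For a spacelike $n$-plane $\Pi$, let $\omega_\Pi$ be the pullback of its volume form under orthogonal projection, all graphs being oriented by $dx$. The projection is injective on weakly spacelike planes and does not decrease their Gram matrices. So $\omega_\Pi(X_1,\dots,X_n)\ge\sqrt{\det g}$ a.e. on an admissible graph. Equality is approached by taking $\Pi$ to have $t$ times the slope of the tangent plane, relative to the splitting $E_i,F_\alpha$, and letting $t\uparrow1$. Indeed, for singular values $\lambda_i\in[0,1]$,
$$
1\ge\prod\frac{1-t\lambda_i^2}{\sqrt{1-t^2\lambda_i^2}}\longrightarrow\prod\sqrt{1-\lambda_i^2}.
$$
Approximating these slopes a.e. by continuous ones of norm at most $t$, we see that the area of $M$ is the infimum of $\int_M\omega_\Pi$ over continuous fields $\Pi$. Each such integral is continuous in $M$, by the weak continuity of the minors of $Du$. Hence a maximizer $M$, the graph of $u$, exists.

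\smallskip
\noindent
\textit{Step 2: Approximation and uniqueness.} Exhaust $\Omega$ by smooth open sets $U_j\subset\subset\Omega$. By \eqref{contract}, the graph of $(1-1/j)u$ satisfies $z\ge|x-x'|^2/(8j)$. A sufficiently fine mollification satisfies the same inequality on $\overline U_j$ with a smaller constant. For close pairs this follows from the concavity of $\la\xi,\xi\ra$ in the $y$-component, and for the remaining pairs from uniform convergence. Proposition \ref{prop:dir} thus gives maximal graphs $M_j$ of functions $u_j$ over $\overline U_j$, whose boundaries $\Gamma_j$ converge to $\Gamma$ in the Hausdorff distance.

Let $\widetilde M$, the graph of $\tilde u$, be any maximizer with boundary $\Gamma$. Both $\widetilde M$ and $M_j$ are achronal, so $z\ge-o(1)$ on $\Gamma\times M_j$ and on $\widetilde M\times\Gamma_j$. By Proposition \ref{prop:comp}, $z\ge-o(1)$ on $\widetilde M\times M_j$. Taking pairs with the same $x$, we obtain
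$$
\sup_{U_j}|u_j-\tilde u|\to0.
$$
In particular, $\widetilde M=M$.

\smallskip
\noindent
\textit{Step 3: Choice of the center.} Fix $p\in M\setminus\Gamma$. Let $\mathcal V$ be the compact set of nonzero null vectors appearing in \eqref{hull}. By Lemma \ref{lem:achr}(a), $M$ contains $\exp_p(tV)$ for $V\in\mathcal V$ and small $t\ge0$. Achronality as $t\to0$ gives $\la V-V',V-V'\ra\ge0$, that is,
\begin{equation}\label{obtuse}
\la V,V'\ra\le0\qquad\text{for }V,V'\in\mathcal V.
\end{equation}
Suppose $0\notin\conv\mathcal V$. We claim there is a point $P$ with
\begin{equation}\label{center}
z_P(p)\le0<\min_\Gamma z_P.
\end{equation}
If $\mathcal V$ is empty, take $P=p$. Otherwise every $W\in\conv\mathcal V$ is nonzero and has $\la W,W\ra\le0$, so its orthogonal projection to the vertical space is nonzero. Separating this compact convex set of projections from the origin, we find a vertical $Y$ with $\la Y,V\ra<0$ on $\mathcal V$. For $q=\exp_pV$, the derivative of $z_q$ at $p$ along $Y$ is $-2\la Y,V\ra>0$. By compactness of $\Gamma$, the point $P=p+\ep Y$ satisfies \eqref{center} for small $\ep>0$.

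\smallskip
\noindent
\textit{Step 4: Gradient estimate.} By \eqref{center}, there is $0<r\le1$ such that $z_P\ge4r^2$ on $\Gamma_j$ for all large $j$. The extrinsic ball $\{z_P<r^2\}$ contains a neighborhood of $p$. So Proposition \ref{prop:grad} bounds the tilt of $M_j$ over a fixed ball about $x_p$. By Lemma \ref{lem:high}, $u_j\to u$ smoothly on a smaller ball. Hence $p$ is regular.

\smallskip
\noindent
\textit{Step 5: Singular points.} Suppose instead that $0=\sum_{i=0}^k\theta_iV_i$ with $\theta_i>0$ and $V_i\in\mathcal V$. Then $M$ contains null segments from $p$, so $p$ is singular. Taking the inner product of this sum with itself and using \eqref{obtuse}, we get $\la V_i,V_j\ra=0$ for all $i,j$. The span of the $V_i$ is then totally isotropic, so its dimension is at most $\min(n,m)$. By Carath\'eodory's theorem we may take $1\le k\le\min(n,m)$.

We check that $\Gamma$ is not acausal in this case. Choose $V_0,V_1$ which are not positive multiples of each other. Shorten them so that $q_i=\exp_pV_i$ are the first points of $\Gamma$ on their geodesics. By Lemma \ref{lem:achr}(a), $f(t)=z(q_0,\exp_ptV_1)\ge0$ on $[0,1]$. Moreover $f(0)=f'(0)=0$, and \eqref{hess} gives $f''\le C(f+|f'|)$. Gronwall's inequality for $f+(f')_+$ shows that $f\equiv0$. Thus $z(q_0,q_1)=0$ with $q_0\ne q_1$. This proves Theorem \ref{thm:plateau}.

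\smallskip
\noindent
\textit{Step 6: Local and flat statements.} In Theorem \ref{thm:reg}, take a chart centered at the given point. The part of $M$ over $\overline B_{1/4}$ is a maximizer, and it is achronal by Lemma \ref{lem:achr}(c). If the point is singular, Steps 3 to 5 provide the required segments, with velocities $\theta_iV_i$. Conversely, no point of a null segment in $M$ is regular.

For Corollary \ref{cor:flat}, translate and dilate into the setting of Theorem \ref{thm:plateau}. Kirszbraun's extension theorem provides an admissible graph. By Step 5, a singular point is a convex combination of points $q_i\in\Gamma$ with $z(q_i,q_j)=0$, so $\varphi$ preserves the distances between their projections. Conversely, let $\bar q=\sum\theta_iq_i$ be such a combination lying over $x\in\Omega$, and let $p=(x,u(x))$. Then
$$
0\le\sum\theta_iz(p,q_i)=z(p,\bar q)=-|p-\bar q|^2.
$$
Hence $p=\bar q$, and \eqref{hull} holds. \qed

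\section{Proof of Theorem \ref{thm:nec}}

\textit{Step 1: Normal coordinates.} A totally isotropic $2$-plane is the graph of an isometry between a spacelike and a timelike $2$-plane. So there are normal coordinates at $p$ in which $K(\ell_1,\ell_2)<0$ for $\ell_i=\pd_{x_i}+\pd_{y_i}$. With $\la\cdot,\cdot\ra_0$ the flat metric and $K$ evaluated at $p$,
$$
\la\xi,\xi\ra_X=\la\xi,\xi\ra_0-\tfrac13K(X,\xi)+O(|X||X\wedge\xi|^2).
$$
Here we used that the remainder is an $O(|X|^3)$ bilinear form which annihilates $X$, by the Gauss lemma. Now $K(X,\xi)$ is a quadratic form in $X\wedge\xi$. So there are $\kappa,C_1>0$, depending on the metric, such that for small $|X|$,
\begin{equation}\label{gain}
\la\xi,\xi\ra_X\ge\la\xi,\xi\ra_0+\kappa\alpha^2-C_1|\beta|^2\qquad\text{if }X\wedge\xi=\alpha\,\ell_1\wedge\ell_2+\beta.
\end{equation}

\smallskip
\noindent
\textit{Step 2: A graph with three null rays.} Write $x=(x',x'')$ and $y=(y',y'')$ with $x',y'\in\re^2$, and let $\theta$ be the polar angle of $x'$. Consider the $C^{1,1}$ graph $M_0$ over $\overline B_r$ given by
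$$
y'=(1-e)x',\qquad y''=0,\qquad e=\ep e_0+\Lambda|x''|^2,\qquad e_0=|x'|^2(1-\cos3\theta).
$$
The function $e$ vanishes exactly on three rays at mutual angles $2\pi/3$. Over them, $M_0$ consists of null geodesics from $p$.

Let $\xi$ be the tangent vector over $\zeta=(\zeta',\zeta'')$. Put $\alpha=x_1\zeta_2-x_2\zeta_1$ and $A=|\zeta''|^2+e|\zeta'|^2$. Let $o(1)$ refer to $r\to0$ with $\ep,\Lambda$ fixed. Since $|De|^2\le C(\ep,\Lambda)e$, direct expansion gives
\begin{gather*}
|\beta|^2\le C|x''|^2|\zeta'|^2+o(1)A,\\
\la\xi,\xi\ra_0=|\zeta''|^2+2e|\zeta'|^2+2\ep(1-e)\,de_0(\zeta')\,(x'\cdot\zeta')+o(1)A.
\end{gather*}
The radial part of $\zeta'$ contributes a nonnegative amount to $de_0(\zeta')(x'\cdot\zeta')$. Using $(3\sin3\theta)^2\le18(1-\cos3\theta)$ for the angular part, we have
$$
2\ep\,de_0(\zeta')(x'\cdot\zeta')\ge-2\ep\sqrt{18e_0}\,|\zeta'||\alpha|\ge-\tfrac12e|\zeta'|^2-36\ep\alpha^2.
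$$
Take $\ep=\kappa/36$, then $\Lambda=2CC_1$, and then $r$ small. By \eqref{gain}, $\la\xi,\xi\ra_X\ge A/2$. So $M_0$ is weakly spacelike, and spacelike off the three rays.

\smallskip
\noindent
\textit{Step 3: The boundary forces a singularity.} Dilate $B_r$ to $B_1$. For small $r$ the chart is almost flat. Let $\Gamma$ be the part of $M_0$ over $\pd B_{1/4}$. By Lemma \ref{lem:achr}(c), it is achronal, and two distinct points of it with $z=0$ would be joined by a null geodesic in $M_0$. That geodesic would lie in the three rays and have a corner at $p$, which is impossible. Hence $\Gamma$ is acausal.

The rays meet $\Gamma$ at $q_i=\exp_pV_i$, where $V_0+V_1+V_2=0$. The function
$$
G(y)=\sum_{i=0}^2z((0,y),q_i)
$$
is strictly concave, with $G(0)=0$ and $DG(0)=0$. Any weakly spacelike graph $u$ with boundary $\Gamma$ is achronal by Lemma \ref{lem:achr}(a), so $G(u(0))\ge0$, and $u(0)=0$. By the same lemma, the graph contains the three null segments from $p$ to the $q_i$. It is therefore singular at $p$. \qed

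\end{document}
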